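\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsfonts, eucal}

\def\k{{\Bbbk}}
\def\g{{\mathfrak g}}
\def\t{{\mathfrak t}}
\def\n{{\mathfrak n}}
\def\b{{\mathfrak b}}
\def\c{{\mathfrak c}}
\def\a{{\mathfrak a}}
\def\A{{\mathbb A}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\NN{{\mathcal N}}
\def\BB{{\mathcal B}}
\def\TT{{\mathcal T}}
\def\WW{{\mathcal W}}
\def\ad{\mathrm{ad\,}}
\def\Spec{\mathrm{Spec}\,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title[The nilpotent cone of a restricted Lie algebra]
{The nilpotent cone of a restricted Lie algebra in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it Mathematics Subject Classification.} Primary 17B50. Secondary 13A50, 17B08.}

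\begin{abstract}
\noindent
Let $\g$ be a finite dimensional restricted Lie algebra over an algebraically closed
field $\k$ of characteristic $p>0$. In 1989 Premet conjectured that the nilpotent
elements of $\g$ form an irreducible variety. We prove this for every $\g$ and every
$p$, including $p=2$ and $p=3$. The proof uses no automorphisms of $\g$ and no
classification results. We then extend two theorems of Chevalley and Kostant to an
arbitrary $\g$. Let $\t$ be a torus of maximal dimension in $\g$ and $\WW$ its toral
stabiliser. We show that a canonical subalgebra $J$ of $\k[\g]$ restricts injectively
into $\k[\t]^\WW$, that the resulting extension is purely inseparable, and that it is
trivial when $\g$ has a toral Cartan subalgebra. Finally, we prove that every fibre of
the map $\g\to\Spec J$ is irreducible and meets $\t$ in a single $\WW$-orbit.
\end{abstract}
\maketitle

\section{\bf Introduction}
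\subsection{}
Let $\g$ be a restricted Lie algebra of finite dimension $d$ over an algebraically
closed field $\k$ of characteristic $p>0$, and let $s=MT(\g)$ be the maximal dimension
of its tori. We write $\NN(\g)$ for the set of elements killed by some iterate of the
$p$-mapping. In \cite{P89}, Premet attached to $\g$ homogeneous polynomial functions
$\psi_0,\ldots,\psi_{s-1}$, the coefficients of a generic $p$-polynomial identity; see
Subsection~\ref{2.2}. Their common zero set is $\NN(\g)$, and all its irreducible
components have dimension $d-s$; see \cite[Theorem~4.2]{P03}. It is conjectured in
\cite{P89} that $\NN(\g)$ is always irreducible.

\subsection{}
The conjecture is classical for Lie algebras of connected algebraic groups, where it
follows from the conjugacy of Borel subgroups; see \cite{Ja}. Premet proved it for the
Jacobson--Witt algebra $W_n$ in \cite{P91}. He showed there that Chevalley's
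Restriction Theorem holds for $W_n$ and that all fibres of the map
$\psi=(\psi_0,\ldots,\psi_{s-1})$ are irreducible. The comparison with Kostant's
results \cite{K63} was completed in \cite{P14}, where the regular elements of $W_n$ and
the normal fibres of $\psi$ are determined. The conjecture has also been confirmed,
under restrictions on $p$, for Poisson algebras \cite{Sk02}, for the series $S$ and $H$
\cite{WCL, Wei}, for the $p$-envelopes of Zassenhaus algebras \cite{C19}, and for some
semisimple Lie algebras \cite{Cth}. In \cite{Cth} it is reduced to the semisimple case.

The proofs in these cases rely on a good supply of automorphisms and on the explicit
form of the algebra. In general neither is available. Already for the contact algebras
the automorphism group has no dense orbit on the tori of maximal dimension \cite{BFS},
and in characteristics $2$ and $3$ the simple Lie algebras have not been classified.

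\subsection{}
The main goal of this paper is to prove the conjecture in full: {\it the variety
$\NN(\g)$ is irreducible for every $\g$ and every $p>0$}; see Theorem~\ref{t1}.

We compare $\NN(\g)$ with the variety $Y_1$ of all elements whose semisimple part
generates a torus of dimension at most $1$. Its dimension exceeds that of $\NN(\g)$ by
one. Taking inverse images under the $p$-mapping and using induction on $d$, we show
that every irreducible component of $Y_1$ contains the whole of $\NN(\g)$. We then pick
a component $C$ of $\NN(\g)$ which is swept out by nil subalgebras of the largest
possible dimension. Engel's theorem enlarges each of these subalgebras by one
dimension, and the enlarged subalgebras sweep out a component of $Y_1$. Our choice of
$C$ prevents that component from containing any other component of $\NN(\g)$.

In Subsection~\ref{3.4} we deduce that the nilpotent elements in a coset of a
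restricted ideal, if there are any, also form an irreducible variety.

\subsection{}
In Section~4 we treat all fibres of $\psi$. These are usually reducible, and the reason
is that $\k[\psi_0,\ldots,\psi_{s-1}]$ need not be integrally closed in $\k[\g]$. Let
$J$ be its integral closure. This algebra replaces the ring of invariants, and it
equals that ring when $\g=W_n$. The role of the Weyl group is played by the toral
stabiliser $\WW\subseteq\mathrm{GL}_s(\F_p)$ of an $s$-dimensional torus $\t$,
introduced by Farnsteiner in \cite{Fa}.

We show that restriction to $\t$ embeds $J$ into $\k[\t]^\WW$, that the image contains
a fixed $p$-power of every invariant, and that the embedding is an isomorphism if $\g$
contains a self-centralising torus; see Theorem~\ref{t2}. Outside the setting of
algebraic groups, restriction theorems of this kind were obtained for $W_n$ in
\cite{P91} and for the series $S$ and $H$ in \cite{BFS, WCL, Wei}. Finally, we prove
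that {\it every fibre of the map $\g\to\Spec J$ is irreducible of dimension $d-s$ and
meets $\t$ in exactly one $\WW$-orbit}; see Theorem~\ref{t3}. Thus Kostant's
irreducibility theorem holds for all restricted Lie algebras. His normality theorem
does not, as \cite{P91, P14} show.

\section{\bf Generalities on the $p$-mapping}
\subsection{}\label{2.1}
The facts recalled in this subsection can be found in \cite[Chapter~2]{SF}. The
$p$-mapping $\pi\colon\g\to\g$, $x\mapsto x^{[p]}$, is a morphism of varieties, and it
is additive on commuting elements. Let $\langle x,[p]\rangle$ be the span of all
$\pi^i(x)$ with $i\ge0$. Every $x\in\g$ is uniquely a sum $x_s+x_n$ of commuting
semisimple and nilpotent elements, and both lie in $\langle x,[p]\rangle$. Since
$\dim\langle x_n,[p]\rangle\le d$, we have $\pi^d(x_n)=0$. The centraliser $\c(x)$ of
$x$ in $\g$ is a restricted subalgebra. A {\it nil subalgebra} is a restricted
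subalgebra contained in $\NN(\g)$.

An element $t$ is {\it toral} if $\pi(t)=t$. Any torus has a basis $t_1,\ldots,t_l$ of
toral elements, and its subtori are the $\k$-spans of the $\F_p$-subspaces of
$\bigoplus_i\F_pt_i$. Given $x\in\g$, choose a torus containing $x_s$ and write
$x_s=\sum_{i=1}^lc_it_i$ in such a basis. We put
$$E(x):=\F_pc_1+\cdots+\F_pc_l\subset\k,\qquad\quad \tau(x):=\dim_{\F_p}E(x).$$
Then $\tau(x)$ is the dimension of the torus $\t_x:=\langle x_s,[p]\rangle$, so that
$\tau(x)\le s$.

The restricted enveloping algebra of our torus is the direct sum of the $p^l$
one-dimensional modules on which the $t_i$ act by scalars from $\F_p$. The restricted
enveloping algebra $u(\g)$ is free over it of rank $p^{d-l}$. Hence the characteristic
polynomial of left multiplication by $x$ in $u(\g)$ is
\begin{equation}\label{charpol}
\det\big(T-x\,|\,u(\g)\big)=\prod_{c\in E(x)}(T-c)^{p^{d-\tau(x)}}.
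\end{equation}
In particular, $E(x)$ depends only on $x$. Note that $E(\pi(x))=\{c^p\,|\,c\in E(x)\}$,
and so $\tau(\pi(x))=\tau(x)$.

For an additive polynomial $g(T)=\sum_ia_iT^{p^i}$ we denote by $g(\pi)$ the morphism
$x\mapsto\sum_ia_i\pi^i(x)$. In the above notation,
\begin{equation}\label{gpi}
g(\pi)(x_s)=\textstyle{\sum}_{i=1}^l\,g(c_i)t_i .
\end{equation}
If $E\subset\k$ is an $\F_p$-subspace of dimension $r$, then
$m_E(T):=\prod_{c\in E}(T-c)$ is an additive polynomial with nonzero linear term.
Moreover, every $\F_p$-linear map $E\to\k$ is given by an additive polynomial. Indeed,
the additive polynomials of degree less than $p^r$ form an $r$-dimensional $\k$-space
which embeds into $\mathrm{Hom}_{\F_p}(E,\k)$.

\subsection{}\label{2.2}
Let $e=e(\g)$ be the least integer $\ge0$ such that $\pi^e(x)$ is semisimple for all
$x$ in a dense open subset of $\g$. By \cite{P86}, we have $e=0$ if and only if $\g$
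contains a self-centralising torus; see also \cite[2.2]{P14}. According to
\cite[Theorem~2]{P89}, there are homogeneous $\psi_0,\ldots,\psi_{s-1}\in\k[\g]$ of
degrees $\deg\psi_i=p^{s+e}-p^{i+e}$ such that
\begin{equation}\label{ppol}
\pi^{s+e}(x)+\textstyle{\sum}_{i=0}^{s-1}\,\psi_i(x)\pi^{i+e}(x)=0
\qquad\quad(\forall\,x\in\g).
\end{equation}
Put $\psi:=(\psi_0,\ldots,\psi_{s-1})\colon\g\to\A^s$ and
$F_x(T):=T^{p^s}+\sum_{i=0}^{s-1}\psi_i(x)T^{p^i}$.

\begin{lemma}\label{l1}
For all $x\in\g$ we have $F_x(T)=\prod_{c\in E(x)}(T-c^{p^e})^{p^{s-\tau(x)}}$.
\end{lemma}
\begin{proof}
The coefficient of $T^{p^{d-s}}$ in (\ref{charpol}) is nonzero exactly when
$\tau(x)=s$. A general element of an $s$-dimensional torus has this property, so it
holds on a dense open subset of $\g$. Let $\tau(x)=s$. Taking semisimple parts in
(\ref{ppol}) and using (\ref{gpi}), we see that $F_x$ vanishes on $E(\pi^e(x))$. This
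set has $p^s$ elements, which proves the formula for such $x$.

By (\ref{charpol}), it follows that
$F_x(T)^{p^{d-s}}=\det\big(T-\pi^e(x)\,|\,u(\g)\big)$ on a dense subset of $\g$, and
hence everywhere. It remains to extract $p^{d-s}$th roots.
\end{proof}

Lemma~\ref{l1} shows that $\psi(x)=\psi(x')$ if and only if $E(x)=E(x')$. It also shows
that for $0\le j\le s$ the set
$$Y_j:=\{x\in\g\,|\,\,\tau(x)\le j\}$$
is the zero locus of $\psi_0,\ldots,\psi_{s-j-1}$. Of course, $Y_0=\NN(\g)$.

From now on we fix an $s$-dimensional torus $\t$ of $\g$ with a basis $t_1,\ldots,t_s$
of toral elements. For $j=0$, the dimension formula in the next lemma is Premet's
\cite[Theorem~4.2]{P03}, and our proof follows his idea of intersecting with $\t$.

\begin{lemma}\label{l2} The following hold:
\begin{itemize}
\item[(i)\,] Every irreducible component of $Y_j$ is a cone of dimension $d-s+j$ and
contains a $j$-dimensional subtorus of $\t$.

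\smallskip

\item[(ii)\,] Every irreducible component of a fibre of $\psi$ has dimension $d-s$ and
meets $\t$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $Z$ be a component of $Y_j$. As $Y_j$ is defined by $s-j$ homogeneous equations,
$Z$ is a cone and $\dim Z\ge d-s+j$. The set $Z\cap\t$ contains $0$, and all its
components have dimension at least $\dim Z+s-d\ge j$. On the other hand, $Y_j\cap\t$ is
the union of the finitely many $j$-dimensional subtori of $\t$. This proves (i).

Now let $Z$ be a component of a fibre of $\psi$, so that $\dim Z\ge d-s$. The closures
$\overline Z$ and $\overline\t$ in $\PP(\g\oplus\k)$ have a nonempty intersection, of
dimension at least $\dim Z+s-d$. The points of $\overline Z$ at infinity lie in
$\PP(\NN(\g))$, because the $\psi_i$ are homogeneous. Since $\NN(\g)\cap\t=\{0\}$, the
projective variety $\overline Z\cap\overline\t$ is contained in $\g$. It is therefore
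finite, and (ii) follows.
\end{proof}

\subsection{}\label{2.3}
Let $P$ be a fibre of $\psi$ and let $P_{\rm ss}$ be the set of its semisimple
elements. Since $E(x)=E(x_s)$, the rule $\sigma(x)=x_s$ defines a retraction
$\sigma\colon P\to P_{\rm ss}$, and
$$\sigma^{-1}(y)=y+\NN(\c(y))\qquad\quad(\forall\,y\in P_{\rm ss}).$$
The tangent space estimate below is a simple form of a computation which underlies the
smoothness of schemes of tori; cf.\ \cite{FV}.

\begin{lemma}\label{l3}
The set $P_{\rm ss}$ is closed in $P$ and $\sigma$ is a morphism. The function
$y\mapsto\dim\c(y)$ is locally constant on $P_{\rm ss}$, and
$\dim T_y(P_{\rm ss})\le d-\dim\c(y)$ for all $y\in P_{\rm ss}$.
\end{lemma}
\begin{proof}
Let $E$ be the common value of $E(x)$ for $x\in P$. Choose an additive polynomial $g$
with $g(c^{p^d})=c$ for all $c\in E$. Since $\pi^d(x)=\pi^d(x_s)$, formula (\ref{gpi})
gives $x_s=g(\pi)(\pi^d(x))$ for all $x\in P$. So $\sigma$ is a morphism, and its fixed
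point set $P_{\rm ss}$ is closed.

By (\ref{gpi}), the morphism $m_E(\pi)$ vanishes on $P_{\rm ss}$. Hence for
$y\in P_{\rm ss}$ we have $m_E(\ad y)=0$, that is, $\ad y$ is diagonalisable with
eigenvalues in the finite set $E$. The dimensions of the eigenspaces are upper
semicontinuous in $y$ and add up to $d$. So each of them is locally constant.

Finally, let $a_0\ne0$ be the linear coefficient of $m_E$. If $v\in\c(y)$, then
$\pi^i(y+\lambda v)=\pi^i(y)+\lambda^{p^i}\pi^i(v)$ for all $\lambda\in\k$. Thus the
differential of $m_E(\pi)$ at $y$ sends $v$ to $a_0v$. As it vanishes on
$T_y(P_{\rm ss})$, we get $T_y(P_{\rm ss})\cap\c(y)=\{0\}$.
\end{proof}

\section{\bf Irreducibility of the nilpotent cone}
\subsection{}\label{3.1}
We first show how the nilpotent cones of centralisers control a fibre of $\psi$. These
cones need not have constant dimension as $y$ varies in a component of $P_{\rm ss}$,
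because $MT(\c(y))$ may drop. Lemma~\ref{l2}(ii) is what keeps the larger ones from
producing extra components.

\begin{prop}\label{p1}
Let $P$ be a fibre of $\psi$ and suppose that $\NN(\c(y))$ is irreducible for all
$y\in P_{\rm ss}$. Then the irreducible components of $P$ are pairwise disjoint.
\end{prop}
\begin{proof}
(a) Let $Z$ be an irreducible component of $P$ and let $M$ be the closure of
$\sigma(Z)$. We claim that $M$ is a connected component of $P_{\rm ss}$.

By Lemma~\ref{l2}(ii), we have $\dim Z=d-s$ and there is a point $y_0\in Z\cap\t$. Put
$b:=\dim\c(y_0)$. As $\t\subseteq\c(y_0)$, we have $MT(\c(y_0))=s$. So
Lemma~\ref{l2}(i), applied to $\c(y_0)$, gives $\dim\sigma^{-1}(y_0)=b-s$. Since
$y_0\in\sigma(Z)$, the theorem on dimensions of fibres yields
$$\dim M\ge(d-s)-(b-s)=d-b.$$
On the other hand, Lemma~\ref{l3} shows that $\dim\c(y)=b$ and
$\dim T_y(P_{\rm ss})\le d-b$ for all $y\in M$. Therefore $P_{\rm ss}$ is smooth of
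dimension $\dim M$ at every point of $M$. So $M$ is an irreducible component of
$P_{\rm ss}$ which meets no other component. The claim follows.

\smallskip

\noindent
(b) Since $\dim\sigma^{-1}(M)=d-s=\dim Z$, there is a dense open subset $M^\circ$ of
$M$ such that for all $y\in M^\circ$ both $\sigma^{-1}(y)$ and $Z\cap\sigma^{-1}(y)$
are nonempty of dimension $d-s-\dim M$. As $\sigma^{-1}(y)$ is irreducible by our
assumption, it lies in $Z$. Thus $\sigma^{-1}(M^\circ)\subseteq Z$.

Suppose that a component $Z'$ of $P$ meets $Z$. By part~(a), the closure of
$\sigma(Z')$ equals $M$. Then $Z'\cap\sigma^{-1}(M^\circ)$ is a nonempty open subset of
$Z'$ contained in $Z$, and so $Z'=Z$.
\end{proof}

\subsection{}\label{3.2}
We shall need the following standard consequence of Engel's theorem.

\begin{lemma}\label{l4}
Let $\n\ne\g$ be a nil subalgebra of $\g$.
\begin{itemize}
\item[(i)\,] There is a restricted subalgebra $\b$ of $\g$ which contains $\n$ as an
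ideal of codimension $1$.

\smallskip

\item[(ii)\,] For any such $\b$ we have $\tau(x)\le1$ for all $x\in\b$. Furthermore,
either $\b$ is nil or $\b\cap\NN(\g)=\n$.
\end{itemize}
\end{lemma}
\begin{proof}
The Lie algebra $\n$ acts on $\g/\n\ne0$ by nilpotent operators. By Engel's theorem,
its normaliser $\mathfrak m$ is strictly larger than $\n$. The restricted Lie algebra
$\mathfrak m/\n$ contains a nonzero element which is either toral or killed by the
$p$-mapping. We take for $\b$ the inverse image of the line spanned by that element.

If $x\in\b$, then $\t_x\subseteq\b$ and $\t_x\cap\n=\{0\}$, so that $\dim\t_x\le1$. If
the $p$-mapping of $\b/\n$ is zero, then $\b$ is nil. Otherwise $\b/\n$ is a torus, and
all nilpotent elements of $\b$ lie in $\n$.
\end{proof}

\subsection{}\label{3.3}
We can now prove Premet's conjecture.

\begin{theorem}\label{t1}
Let $\g$ be a finite dimensional restricted Lie algebra over an algebraically closed
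field of characteristic $p>0$. Then $\NN(\g)$ is an irreducible variety of dimension
$\dim\g-MT(\g)$.
\end{theorem}
\begin{proof}
(a) The dimension is given by Lemma~\ref{l2}(i). We prove irreducibility by induction
on $d$, and we write $\NN$ for $\NN(\g)$. If $s=0$ then $\NN=\g$. So let $s\ge1$.

Suppose that the centre of $\g$ contains a nonzero toral element $t$. If $x\in\g$ is
nilpotent modulo $\k t$, then $x_s\in\k t$, and $x_n$ is the only nilpotent element of
$x+\k t$. Hence the projection $\g\to\g/\k t$ maps $\NN$ bijectively onto
$\NN(\g/\k t)$. This map is finite, because the closed cone $\NN$ meets $\k t$
trivially. It is therefore a homeomorphism, and $\NN$ is irreducible by induction.

So we may assume that $\c(t)\ne\g$ for every nonzero toral element $t$. Consider the
fibre
$$P:=\{x\in\g\,|\,\,E(x)=\F_p\}=\{x\in Y_1\,|\,\,\psi_{s-1}(x)=-1\}$$
of $\psi$. Its semisimple elements are precisely the nonzero toral elements of $\g$. By
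the induction hypothesis and Proposition~\ref{p1}, each of them lies on a unique
irreducible component of $P$. We write $P(t)$ for the component containing $t$.

\smallskip

\noindent
(b) We claim that a nonzero toral element $t$ lies on only one irreducible component of
$Y_1$. Let $Z$ be such a component. Then $\dim Z=d-s+1$ by Lemma~\ref{l2}(i). The set
$Z\cap P$ contains $t$ and is defined in $Z$ by one equation. So it has a component
through $t$ of dimension at least $d-s$. In view of Lemma~\ref{l2}(ii), this must be
$P(t)$.

As $Z$ is a cone, it contains the closure of $\k^\times P(t)$. That closure is
irreducible, and it is strictly larger than $P(t)$ because it contains $0$. Comparing
dimensions, we see that it equals $Z$. Thus $Z$ is determined by $t$.

\smallskip

\noindent
(c) Next we show that every irreducible component $Z$ of $Y_1$ contains $\NN$. Let $Z'$
be an irreducible component of $(\pi^d)^{-1}(Z)$. This inverse image is isomorphic to
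the intersection of $\g\times Z$ with the graph of $\pi^d$ in the affine space
$\g\times\g$. Hence
$$\dim Z'\ge(d+\dim Z)+d-2d=\dim Z.$$
Since $\tau\circ\pi=\tau$, we also have $Z'\subseteq Y_1$. So $Z'$ is an irreducible
component of $Y_1$.

By Lemma~\ref{l2}(i), there is a nonzero toral element $t\in Z'$. Then
$t=\pi^d(t)\in Z$, and part~(b) gives $Z'=Z$. We conclude that
$(\pi^d)^{-1}(Z)\subseteq Z$. As $0\in Z$, this yields
$\NN=(\pi^d)^{-1}(0)\subseteq Z$.

\smallskip

\noindent
(d) For $j\ge0$ let $\NN_j$ be the union of all $j$-dimensional nil subalgebras of
$\g$. These subalgebras form a closed subset of the Grassmannian $\mathrm{Gr}_j(\g)$,
so $\NN_j$ is closed in $\g$. Every $x\in\NN$ lies in the nil subalgebra
$\langle x,[p]\rangle$. Hence $\NN=\NN_0\cup\cdots\cup\NN_{d-1}$.

Let $n$ be the {\it largest} integer such that $\NN_n$ contains an irreducible
component of $\NN$, and let $C$ be such a component. Let
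$\BB\subseteq\mathrm{Gr}_n(\g)\times\mathrm{Gr}_{n+1}(\g)$ be the set of all pairs
$(\n,\b)$ such that $\n$ is a nil subalgebra and $\b$ is a restricted subalgebra
containing $\n$ as an ideal. These conditions are closed, so $\BB$ is a projective
variety. For an irreducible component $\BB'$ of $\BB$ we put
$$C(\BB'):=\bigcup_{(\n,\b)\in\BB'}\n,\qquad\quad
Z(\BB'):=\bigcup_{(\n,\b)\in\BB'}\b.$$
Each of these sets is the image of a vector subbundle of $\BB'\times\g$ under the
proper map $\BB'\times\g\to\g$. Hence both are closed and irreducible.

By Lemma~\ref{l4}(i), the union of all $C(\BB')$ is $\NN_n$. So we can choose $\BB'$
with $C\subseteq C(\BB')$. As $C$ is a component of $\NN$, we then have $C=C(\BB')$.
Put $Z:=Z(\BB')$. Lemma~\ref{l4}(ii) shows that
\begin{equation}\label{key}
C\subseteq Z\subseteq Y_1\qquad\mbox{and}\qquad Z\cap\NN\subseteq C\cup\NN_{n+1}.
\end{equation}

If $Z=C$, then $\b$ is nil for all $(\n,\b)\in\BB'$. This gives
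$C\subseteq\NN_{n+1}$, contrary to our choice of $n$. Therefore $\dim Z>\dim C=d-s$,
and $Z$ is an irreducible component of $Y_1$. By part~(c), it contains $\NN$. Now
(\ref{key}) yields
$$\NN=C\cup\NN_{n+1}.$$
Any component of $\NN$ other than $C$ would lie in $\NN_{n+1}$, which is again
impossible by our choice of $n$. Hence $\NN=C$.
\end{proof}

\begin{rem}
The theorem has some content in characteristic $2$ which has no counterpart for odd
$p$. If $p=2$ and $A$ is a finite dimensional associative $\k$-algebra with an
involution, then the symmetric elements of $A$ form a restricted Lie algebra, since
$[a,b]=ab+ba$. So the nilpotent symmetric elements of $A$ form an irreducible variety.
For $p>2$, the nilpotent symmetric $2\times2$ matrices form a union of two lines.
\end{rem}

\subsection{}\label{3.4}
Theorem~\ref{t1} implies a relative version of itself. It is analogous to the
irreducibility of the set of unipotent elements in a connected component of an
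algebraic group; see \cite{Sp}.

\begin{corollary}\label{c1}
Let $\a$ be a restricted ideal of $\g$, and let $x\in\g$ be nilpotent modulo $\a$. Then
$\NN(\g)\cap(x+\a)$ is irreducible of dimension $\dim\a-MT(\a)$.
\end{corollary}
\begin{proof}
Let $\bar x$ be the image of $x$ in $\g/\a$. By Theorem~\ref{t1}, we may assume that
$\bar x\ne0$. Replacing $\g$ by $\langle x,[p]\rangle+\a$, we may also assume that
$\g/\a$ has a basis $\bar x,\pi(\bar x),\ldots,\pi^{l-1}(\bar x)$ with
$\pi^l(\bar x)=0$. Then every torus of $\g$ lies in $\a$, so $MT(\g)=MT(\a)$. The set
$V:=\NN(\g)\cap(x+\a)$ is nonempty, as it contains $x_n$.

For $a=(a_0,\ldots,a_{l-1})\in U:=\k^\times\times\k^{l-1}$ put
$g_a(T):=\sum_ia_iT^{p^i}$. Under composition, $g_a$ is invertible modulo $T^{p^d}$.
Its inverse is an additive polynomial $h_a$ whose coefficients are regular functions
of $a\in U$. Thus $g_a(\pi)$ and $h_a(\pi)$ are mutually inverse automorphisms of the
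variety $\NN(\g)$.

If $z\in V$, then the image of $g_a(\pi)(z)$ in $\g/\a$ has coordinates $a$. It follows
that $(a,z)\mapsto g_a(\pi)(z)$ is an isomorphism of $U\times V$ onto the open subset
of $\NN(\g)$ on which the coordinate of $\bar x$ is nonzero. By Theorem~\ref{t1}, the
variety $U\times V$ is irreducible of dimension $l+\dim\a-MT(\a)$, and the result
follows.
\end{proof}

\section{\bf The restriction theorem and the fibres of $\psi$}
\subsection{}\label{4.1}
Let $\Gamma\cong\mathrm{GL}_s(\F_p)$ be the automorphism group of the restricted Lie
algebra $\t$. It acts on the right on the variety $\TT$ of all embeddings of restricted
Lie algebras $\varphi\colon\t\to\g$. By \cite{FV} and \cite[(4.1)]{Fa}, the variety
$\TT$ is smooth and $\Gamma$ permutes its connected components transitively; see also
\cite[Theorem~1.1]{BFS}. Let $\TT_0$ be the component containing the inclusion
$\iota\colon\t\to\g$. The {\it toral stabiliser} $\WW$ is the stabiliser of $\TT_0$ in
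$\Gamma$. It is the Weyl group when $\g$ is of classical type \cite{Fa}.

Let $J$ be the integral closure of $\k[\psi]:=\k[\psi_0,\ldots,\psi_{s-1}]$ in
$\k[\g]$, and let $j\colon\k[\g]\to\k[\t]$ be the restriction map. To extend invariants
from $\t$ to $\g$ we adapt the classical argument with a Galois covering of the regular
set. The covering comes from $\TT_0$, much as the principal bundles of \cite{Fa} do.

\begin{theorem}\label{t2} The following hold:
\begin{itemize}
\item[(i)\,] The algebra $J$ is a finite $\k[\psi]$-module. It consists of all
polynomial functions which are constant on each connected component of each fibre of
$\psi$.

\smallskip

\item[(ii)\,] The map $j$ embeds $J$ into $\k[\t]^\WW$, and $h^{p^e}\in j(J)$ for all
$h\in\k[\t]^\WW$.

\smallskip

\item[(iii)\,] If $\g$ contains a self-centralising torus, then
$j\colon J\to\k[\t]^\WW$ is an isomorphism.
\end{itemize}
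\end{theorem}
\begin{proof}
(a) Let $J'$ be the algebra of functions described in (i). An element of $J$ takes only
finitely many values on a fibre of $\psi$, so $J\subseteq J'$. By Lemma~\ref{l2}(ii),
the map $j$ is injective on $J'$. If $y=\sum_ic_it_i\in\t$, then each $c_i^{p^e}$ is a
root of $F_y$ by Lemma~\ref{l1}. Hence $\k[\t]$ is a finite $\k[\psi]$-module, and so
is its submodule $j(J')\cong J'$. Therefore $J'=J$, which proves (i).

For $y\in\t$ and $\varphi\in\TT$ we have $E(\varphi(y))=E(y)$. Also,
$\iota\circ w\in\TT_0$ for all $w\in\WW$. Consequently,
\begin{equation}\label{conn}
\{\varphi(y)\,|\,\,\varphi\in\TT_0\}\ \mbox{ is a connected subset of }\
\psi^{-1}(\psi(y))\ \mbox{ containing }\ \WW y.
\end{equation}
In view of (i), this shows that $j(J)\subseteq\k[\t]^\WW$.

\smallskip

\noindent
(b) We may assume that $s\ge1$. Let $\g^\circ:=\{x\in\g\,|\,\,\psi_0(x)\ne0\}$. For
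$x\in\g^\circ$ the element $\pi^e(x)$ is semisimple by (\ref{ppol}). The polynomial
$F_x$ is separable, and its set of roots is $E(\pi^e(x))$. Let $\Sigma$ be the variety
of all pairs $(x,y)\in\g^\circ\times\t$ such that the coordinates $c_1,\ldots,c_s$ of
$y$ form an $\F_p$-basis of that set. It is open and closed in the $s$-fold fibre power
of the finite \'etale covering $\{(x,c)\,|\,F_x(c)=0\}\to\g^\circ$. Hence
$\Sigma\to\g^\circ$ is a finite \'etale covering, and $\Gamma$ acts simply transitively
on its fibres.

Let $(x,y)\in\Sigma$. The torus $\t_x$ has a basis of toral elements in which
$\pi^e(x)$ has coordinates $c_1,\ldots,c_s$. So there is $\varphi_{x,y}\in\TT$ with
$\varphi_{x,y}(y)=\pi^e(x)$. Since $y,\pi(y),\ldots,\pi^{s-1}(y)$ is a basis of $\t$,
the equalities
$$\varphi_{x,y}\big(\pi^i(y)\big)=\pi^{i+e}(x)\qquad\quad(0\le i\le s-1)$$
show that $\varphi_{x,y}$ is unique and that $(x,y)\mapsto\varphi_{x,y}$ is a morphism
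$\Sigma\to\TT$. By uniqueness, $\varphi_{x,wy}=\varphi_{x,y}\circ w^{-1}$ for all
$w\in\Gamma$.

Let $\Sigma_0$ be the inverse image of $\TT_0$. It is open and closed in $\Sigma$. As
$\Gamma$ is transitive on the components of $\TT$, every fibre of
$\Sigma_0\to\g^\circ$ is a single free $\WW$-orbit. Thus $\Sigma_0\to\g^\circ$ is an
\'etale Galois covering with group $\WW$, and $\k[\Sigma_0]^\WW=\k[\g^\circ]$.

\smallskip

\noindent
(c) Let $h\in\k[\t]^\WW$. By part~(b), there is $\tilde h\in\k[\g^\circ]$ such that
$\tilde h(x)=h(y)$ for all $(x,y)\in\Sigma_0$. The coordinates of $y$, regarded as
functions on $\Sigma_0$, are roots of the monic polynomial $F_x$. So they are integral
over $\k[\psi]$, and hence so is $\tilde h$. As $\k[\g]$ is integrally closed in its
field of fractions, we get $\tilde h\in J$.

If $y\in\t\cap\g^\circ$, then $\varphi_{y,\pi^e(y)}=\iota$ and
$(y,\pi^e(y))\in\Sigma_0$. Therefore $j(\tilde h)=h\circ\pi^e$. Since $\WW$ acts on
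$\t$ by matrices over $\F_p$, the space $\k[\t]^\WW$ is spanned by polynomials with
coefficients in $\F_p$. For these we have $h\circ\pi^e=h^{p^e}$. This proves (ii), and
(iii) is the case $e=0$.
\end{proof}

\begin{rem}
Let $G$ be the identity component of the automorphism group of the restricted Lie
algebra $\g$. Its orbits are connected and lie in fibres of $\psi$, so
$J\subseteq\k[\g]^G$ by Theorem~\ref{t2}(i). If $G\cdot\t$ is dense in $\g$, then $j$
embeds $\k[\g]^G$ into the finite $\k[\psi]$-module $\k[\t]$, and hence $J=\k[\g]^G$.
This applies to $W_n$, for a suitable $\t$, in the setting of \cite{P91, P14}.
\end{rem}

\begin{rem}
The exponent in Theorem~\ref{t2}(ii) cannot be dropped. Let $\mathcal O=\k[X]/(X^p)$,
let $\partial=d/dX$, and let
$\g=\k\partial\oplus\mathcal O\subseteq\mathfrak{gl}(\mathcal O)$. For $x=a\partial+f$
we have $x^p=q(x)1$, where $q(x)=f(0)^p+a^{p-1}\partial^{p-1}(f)$. Here $\t=\k1$, the
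group $\WW$ is trivial, $e=1$ and $\psi_0=-q^{p-1}$. So $q\in J$. The function $j(q)$
is a $p$th power in $\k[\t]$, but $q$ is not a $p$th power in $\k[\g]$. As $j$ is
injective on $J$, it follows that $j(J)\ne\k[\t]$.
\end{rem}

\subsection{}\label{4.2}
By Theorem~\ref{t2}(i), the algebra $J$ is finitely generated. Let
$\chi\colon\g\to\Spec J$ be the morphism induced by the inclusion $J\subseteq\k[\g]$.
Our last result contains Theorem~\ref{t1} as the case of the fibre through $0$.

\begin{theorem}\label{t3}
For any finite dimensional restricted Lie algebra $\g$ over $\k$ the following hold:
\begin{itemize}
\item[(i)\,] Every fibre of $\chi$ is irreducible of dimension $d-s$ and meets $\t$ in
exactly one $\WW$-orbit.

\smallskip

\item[(ii)\,] The fibres of $\chi$ are precisely the irreducible components of the
fibres of $\psi$.

\smallskip

\item[(iii)\,] The morphism $\chi$ is surjective and open, and the inverse image of
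any irreducible subvariety of $\Spec J$ is irreducible.
\end{itemize}
\end{theorem}
\begin{proof}
(a) Since $\k[\t]$ is finite over $j(J)\cong J$, the restriction of $\chi$ to $\t$ is
finite and surjective. The elements of $\k[\t]^\WW$ separate the $\WW$-orbits in $\t$,
and so do their $p^e$th powers. By Theorem~\ref{t2}(ii), each fibre of $\chi$ therefore
meets $\t$ in exactly one $\WW$-orbit.

Theorem~\ref{t1} shows that the assumption of Proposition~\ref{p1} holds for every
fibre $P$ of $\psi$. So the irreducible components of $P$ are its connected components.
Let $Q$ be a fibre of $\chi$. As $\k[\psi]\subseteq J$, it lies in some $P$, and by
Theorem~\ref{t2}(i) it is a union of components of $P$. Each of these meets $\t$ by
Lemma~\ref{l2}(ii), and hence meets the orbit $Q\cap\t$. By (\ref{conn}), that orbit
lies in one connected component of $P$. Thus $Q$ is a single irreducible component of
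$P$. This proves (i) and (ii).

\smallskip

\noindent
(b) The algebra $J$ is integrally closed in $\k[\g]$, so $\Spec J$ is a normal variety.
It has dimension $s$ by part~(a). A dominant morphism from an irreducible variety to a
normal one is open if all components of its fibres have the generic dimension
\cite[AG~18.4]{Bo}. Hence $\chi$ is open.

Let $V\subseteq\Spec J$ be irreducible. The map $\chi^{-1}(V)\to V$ is open, so the
images of any two nonempty open subsets of $\chi^{-1}(V)$ have a common point. The
fibre over that point is irreducible and meets both subsets. Therefore they intersect,
and $\chi^{-1}(V)$ is irreducible.
\end{proof}

\begin{corollary}\label{c2}
For $y\in\t$, the irreducible components of $\psi^{-1}(\psi(y))$ are in bijection with
the $\WW$-orbits in $\Gamma y$. In particular, all fibres of $\psi$ are irreducible if
and only if $\WW=\Gamma$.
\end{corollary}
\begin{proof}
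Two elements $y,y'\in\t$ satisfy $E(y)=E(y')$ if and only if $y'\in\Gamma y$. So
$\psi^{-1}(\psi(y))\cap\t=\Gamma y$, and the first statement follows from
Theorem~\ref{t3}. For the second, note that every fibre of $\psi$ meets $\t$ and that
$\Gamma$ acts freely on $\Gamma y$ when $\tau(y)=s$.
\end{proof}

\begin{rem}
(1) For $p\ge3$, it is proved in \cite[Theorem~A]{BFS} that $\WW=\Gamma$ for the
restricted Lie algebras of Cartan type. So all fibres of $\psi$ are irreducible for
these algebras. This includes the contact series, where no torus has a dense orbit
under the automorphism group.

\smallskip

\noindent
(2) By \cite[Theorem~3]{P14}, the singular fibres of $\psi$ for $W_n$ are not normal.
Our argument is global and says nothing about singularities. We do not know whether the
normalisation map of $\NN(\g)$ is always bijective.

\smallskip

\noindent
(3) If $\g$ is defined over $\F_q$, then Theorem~\ref{t1} and the Lang--Weil estimate
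show that the number of nilpotent elements in $\g(\F_{q^m})$ is asymptotic to
$q^{m(d-s)}$ as $m\to\infty$. For $W_n$, Skryabin proved that the two numbers are equal
\cite{Sk14}. We do not determine the exact number for a general $\g$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BFS} J.-M. Bois, R. Farnsteiner and B. Shu, {\it Weyl groups for non-classical
restricted Lie algebras and the Chevalley restriction theorem}, Forum Math. {\bf 26}
(2014), 1333--1379; arXiv:1003.4358.

\bibitem{Bo} A. Borel, {\it Linear Algebraic Groups}, 2nd ed., Graduate Texts in
Mathematics, Vol. 126, Springer, 1991.

\bibitem{C19} C. Chen, {\it The nilpotent variety of $W(1;n)_p$ is irreducible},
J. Algebra Appl. {\bf 18} (2019); arXiv:1707.02881.

\bibitem{Cth} C. Chen, {\it Nilpotent varieties of some finite dimensional restricted
Lie algebras}, PhD thesis, University of Manchester, 2019; arXiv:1910.00954.

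\bibitem{Fa} R. Farnsteiner, {\it Varieties of tori and Cartan subalgebras of
restricted Lie algebras}, Trans. Amer. Math. Soc. {\bf 356} (2004), 4181--4236.

\bibitem{FV} R. Farnsteiner and D. Voigt, {\it Schemes of tori and the structure of
tame restricted Lie algebras}, J. London Math. Soc. (2) {\bf 63} (2001), 553--570.

\bibitem{Ja} J. C. Jantzen, {\it Nilpotent orbits in representation theory}, in: Lie
Theory, Progress in Mathematics, Vol. 228, Birkh\"auser, 2004, pp. 1--211.

\bibitem{K63} B. Kostant, {\it Lie group representations on polynomial rings}, Amer. J.
Math. {\bf 85} (1963), 327--404.

\bibitem{P86} A. Premet, {\it On Cartan subalgebras of Lie $p$-algebras}, Math.
USSR-Izv. {\bf 29} (1987), 145--157.

\bibitem{P89} A. Premet, {\it Regular Cartan subalgebras and nilpotent elements in
restricted Lie algebras}, Mat. Sb. {\bf 180} (1989); English transl. in Math. USSR-Sb.
{\bf 66} (1990), 555--570.

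\bibitem{P91} A. Premet, {\it The theorem on restriction of invariants and nilpotent
elements in $W_n$}, Math. USSR-Sb. {\bf 73} (1992), 135--159.

\bibitem{P03} A. Premet, {\it Nilpotent commuting varieties of reductive Lie algebras},
Invent. Math. {\bf 154} (2003), 653--683.

\bibitem{P14} A. Premet, {\it Regular derivations of truncated polynomial rings}, arXiv
preprint, 2014; published in Contemp. Math., Vol. 652, Amer. Math. Soc., 2015.

\bibitem{Sk02} S. Skryabin, {\it Invariants of finite group schemes}, J. London Math.
Soc. (2) {\bf 65} (2002), 339--360.

\bibitem{Sk14} S. Skryabin, {\it Nilpotent elements in the Jacobson--Witt algebra over
a finite field}, Transform. Groups {\bf 19} (2014), 927--940.

\bibitem{Sp} N. Spaltenstein, {\it Classes unipotentes et sous-groupes de Borel},
Lecture Notes in Mathematics, Vol. 946, Springer, 1982.

\bibitem{SF} H. Strade and R. Farnsteiner, {\it Modular Lie Algebras and Their
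Representations}, Marcel Dekker, 1988.

\bibitem{Wei} J. Wei, {\it The nilpotent variety and invariant polynomial functions in
the Hamiltonian algebra}, arXiv:1401.6532.

\bibitem{WCL} J. Wei, H. Chang and X. Lu, {\it The variety of nilpotent elements and
invariant polynomial functions on the special algebra $S_n$}, Forum Math. {\bf 27}
(2015), 1689--1715.

\end{thebibliography}
\end{document}
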